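\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\tJ}{\widetilde J}
\newcommand{\tV}{\widetilde V}
\newcommand{\tE}{\widetilde E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rasmussen's invariant and covering links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that if the Bing double of a knot $K$ is smoothly concordant to a split link, then Rasmussen's invariant $s(K)$ vanishes over every field. This settles a question left open by Ruberman and Strle. We also show that the $t$-twisted positive Whitehead double of $K$ has infinite concordance order whenever $t<s(K)$. Both results come from a genus bound for $s$ in cyclic covers. In particular, $s$ bounds the genus of surfaces in the infinite cyclic cover of the complement of any $2$-knot.
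\end{abstract}
\maketitle

\section{Introduction}
Several old conjectures in concordance assert that doubling cannot hide the failure of a knot $K$ to be slice. This is expected for the Whitehead double \cite[Problem 1.38]{Ki}, for the Bing double $B(K)$, and, with concordance to a split link in place of sliceness, for the parallel link studied by Ruberman and Strle \cite{RS}. Much of the evidence comes from covering links. Cha, Livingston and Ruberman \cite{CLR} observed that if $B(K)$ is slice, then one slice disk lifts to a cover branched along the other, and there it is bounded by $K\#K^r$. The cover is a rational homology ball, so Heegaard Floer theory applies. It gives the vanishing of $\tau(K)$ \cite{CLR} and of the normalized $d$-invariants of surgeries on $K$ \cite{RS}; see also \cite{CK}.

This argument does not apply to Rasmussen's invariant \cite{Ra}, whose genus bound is proved with movies in $S^3\times I$. Ruberman and Strle point out in \cite[\S1]{RS} that it was unknown whether $s(K)$ must vanish when $B(K)$ is slice. We prove that it must. Throughout, we work in the smooth category, $\F$ is an arbitrary field, $p\ge0$ is its characteristic, and $s$ is the Rasmussen invariant over $\F$.

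\begin{thm}\label{T:bing}
If $B(K)$ is concordant to a split link, then $s(K)=0$. More generally, if $B(K)$ and $B(K')$ are concordant, then $s(K)=s(K')$.
\end{thm}

Write $D_+(K,t)$ for the $t$-twisted Whitehead double with positive clasp. Hedden \cite{He} proved that it has infinite concordance order when $t<2\tau(K)$. The same holds for $s$.

\begin{thm}\label{T:whitehead}
If $t<s(K)$, then $D_+(K,t)$ bounds no null-homologous disk in a punctured connected sum of copies of $\CPb$, and it has infinite order in the concordance group. In particular, the untwisted double of a knot with $s(K)>0$ is not slice.
\end{thm}

Earlier applications of Khovanov homology to these questions evaluate $s$ on the double itself. In this way Cimasoni \cite{Ci} showed that $B(K)$ is not slice when the Thurston--Bennequin number of $K$ is nonnegative. That approach does not see $s(K)$: Lewark and Zibrowius \cite{LZ} proved that, over $\F_2$, the value $s(D_+(K,t))$ is governed by a concordance homomorphism linearly independent of $s$. Instead, we carry Rasmussen's bound into the cover.

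\begin{thm}\label{T:cover}
Let $S\subset S^4$ be a $2$-knot and let $\tE$ be the cyclic cover of $S^4-S$ with group $\Z/p\Z$, infinite if $p=0$. If a knot $K$ in the boundary of a $4$-ball in $\tE$ bounds an oriented surface of genus $g$ in the complement of that ball, then $|s(K)|\le2g$.
\end{thm}

\begin{cor}\label{C:lift}
Let $J\cup U$ be a two-component link with $U$ unknotted and linking number zero. Let $\tJ\subset\R^3$ be a lift of $J$ to the infinite cyclic cover of $S^3-U$. In characteristic zero, $s(\tJ)$ is a concordance invariant of such links.
\end{cor}

All of these results follow from one inequality, Theorem~\ref{T:main}. Its proof has two parts. First we deform a quotient of the Khovanov complex of a link in $S^3-U$, giving each strand a weight that records its sheet in the cover. When the deformation parameter $a$ is inverted, different sheets pass through each other and the lifted link appears. This adapts the deformation of Batson and Seed \cite{BS}, developed further in \cite{GH,GL,Ma,Sa}. In those papers weights are constant on components, whereas ours jump along a component.

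The deformed complex is only natural for cobordisms that miss $U\times I$, and the second part deals with a knotted slice disk for $U$. Because $a$ has homological degree $2$, the obstructions lie in positive homological degree. We kill them by adding cables of the attaching circles in a handle decomposition. Here we borrow ideas from the theory of skein lasagna modules \cite{MWW}: the $2$-handle formula of Manolescu and Neithalath \cite{MN}, the relation between belts and Rozansky's projector found by Sullivan and Zhang \cite{SZ}, and the treatment of $1$-handles in \cite{RSWWZ}. We prove the versions we need directly, over any field.

The doubling conjectures themselves remain open. Our argument also takes only one cover, so it does not reach iterated Bing doubles.

\section{Preliminaries}
Links and surfaces are oriented, and $|L|$ is the number of components of $L$. A \emph{cable} of a framed link consists of finitely many parallel copies of its components, with any orientations. An \emph{annulus along} a component is a boundary-parallel annulus in $S^3\times I$ joining two adjacent, oppositely oriented copies. It is \emph{incoming} or \emph{outgoing} according to the end that contains its boundary.

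\subsection{The Bar-Natan complex}\label{S:BN}
Let $C(D)$ be the complex over $\F[H]$ associated to a diagram $D$ by the Frobenius algebra $\F[H][X]/(X^2-HX)$. For tangles we use the corresponding category of dotted cobordisms \cite{BN}. Degrees are written $(h,q)$. The differential $d$ has degree $(1,0)$, and $H$ and $X$ have degree $(0,-2)$.

Checkerboard color the plane with the unbounded region white. For a point $u$ of $D$ let $X_u$ be multiplication by $X$ at $u$. Put $x_u=X_u$ if the region on the left at $u$ is black, and $x_u=H-X_u$ otherwise. Thus $x_u^2=Hx_u$. At a crossing $c$ let $h_c$ be the saddle running against the differential, with the usual Koszul sign. The $h_c$ have degree $(-1,-2)$, square to zero, anticommute, and commute with the $x_u$. By neck cutting, the sign of $h_c$ can be chosen so that
\begin{equation}\label{E:slide}
dh_c+h_cd=x_{\rm over,out}-x_{\rm over,in}=-(x_{\rm under,out}-x_{\rm under,in}).
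\end{equation}

A movie of a cobordism $\Gamma$ with $j$ dots, each acting by $x$, gives a map $C(\Gamma)$ of degree $(0,\chi(\Gamma)-2j)$. Up to sign and homotopy it depends only on the isotopy class of $\Gamma$ in $S^3\times I$ \cite{BN,MWW,LS}, and dots may be moved within components. A trivial sphere with one dot acts by $1$. Attaching a tube with feet $u,u'$ multiplies the map by $\pm(x_u+x_{u'}-H)$.

After inverting $H$, the idempotents $x_u/H$ split the complex. By \eqref{E:slide}, a summand in which the value of $x$ changes at a crossing is contractible. The remaining summands have rank one. Their generators $\alpha_o$ correspond to the orientations $o$ of the link $L$, with $x=H$ where $o$ is the given orientation and $x=0$ elsewhere. For the given orientation we take the cycle $\alpha_L\in C^0(D)$ that labels every Seifert circle by $x$. An undotted cobordism takes $\alpha_o$ to a sum, with unit coefficients, over its orientations extending $o$, of the corresponding outgoing generators. This follows by composing the formulas for elementary moves \cite[\S4]{Ra}, \cite{MTV}.

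The number $s(L)-1$ is the largest quantum degree of a homogeneous homology class of $C(L)$ that becomes a nonzero multiple of $\alpha_L$ when $H$ is inverted \cite{Ra,BW}. It is additive under split union. Define $\hat s(L)+1$ in the same way, asking only that the coefficient of $\alpha_L$ be nonzero. For a knot, the homology modulo torsion has generators in degrees $s\pm1$, and the upper one is a multiple of neither $\alpha_o$. From this and from tensor products,
\begin{equation}\label{E:shat}
\hat s(K)=s(K)\text{ for knots},\qquad \hat s(L\sqcup L')\ge\hat s(L)+\hat s(L')+1 .
\end{equation}

Call a link \emph{standard} if it is a split union of positive torus links $T(n,n)$, $n\ge1$, in each of which the numbers $n_\pm$ of strands running in the two directions differ by at most one.

\begin{proposition}[Ren {\cite[Theorems 1.1 and 2.1]{Ren}}]\label{P:ren}
If $L$ is standard, then $s(L)-1=-|L|$, and $C(L)$ is homotopy equivalent to a complex supported in degrees $h\le0$.
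\end{proposition}

For the second statement, Ren shows that the integral Khovanov homology of the coherently oriented $T(n,n)$ vanishes for $h>\lfloor n^2/2\rfloor$. Our orientation lowers $h$ by $2n_+n_-=\lfloor n^2/2\rfloor$, and Gaussian elimination reduces $C(L)$ to a free complex whose ranks are those of Khovanov homology over $\F$.

\subsection{Belts}
In this subsection we work over $\Lambda=\F[H]/(H^N)$, for a fixed $N\ge1$. A \emph{flat} tangle is a diagram in a rectangle with no crossings or circles. Its \emph{through-degree} is the number of arcs joining the bottom to the top. Let $1_m$ be the identity tangle. Let $\beta_m$ be the complex of a circle, or \emph{belt}, around $m$ vertical strands, normalized as if $m$ of its $2m$ crossings were positive. Products denote stacking. By Reidemeister II moves, belts commute with flat tangles up to homotopy equivalence, with no shift in degree.

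\begin{lemma}\label{L:belt}
For each even $m$ there are $n\ge1$ and a bounded complex $G\simeq\beta_m^{2n}$ of sums of shifted flat tangles with the following property. Let $G^0_0$ be the sum of the terms of $G^0$ of through-degree zero. Then every chain map $1_m\to G$ of degree $(0,-2n)$ takes values in $G^0_0$, and every chain map $G\to1_m$ of that degree vanishes on all the other terms.
\end{lemma}
\begin{proof}
We may assume $m>0$. We first claim that for $j\ge1$, the complex $\beta_j$ is equivalent to one in which $1_j$ occurs exactly twice, with shifts $\pm(j,j+1)$.

Divide the belt into a lower and an upper arc. A resolution of the $j$ crossings on the lower arc that joins no two bottom endpoints is determined by its height $i\in\{0,\dots,j\}$ in the cube. It has a single cup, in the $i$-th of the $j+1$ possible positions. The same holds for the upper arc, with a cap. So the resolutions of through-degree $j$ are $(i,i)$, which is $1_j$ with a circle, and $(i,i\pm1)$, which is $1_j$. Replace each circle by two summands labelled $1$ and $X$. The merge $(i,i)\to(i,i+1)$ is an isomorphism on the summand $1$. The split $(i+1,i)\to(i+1,i+1)$ has an isomorphism as its component to the summand $X$. These $2j$ isomorphisms involve distinct summands and start in distinct homological degrees, so they can all be cancelled. What remains of through-degree $j$ is $(0,0)$ labelled $X$ and $(j,j)$ labelled $1$. This proves the claim.

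For a term with shift $(h,q)$ put $\omega=q-(1+\frac1m)h$. If $1\le j\le m$, the two copies of $1_j$ above have $|\omega|=1-\frac jm\le1-\frac1m$. We next claim that for $j\le m$ there is a constant $c_j$ such that, for all $r$, the complex $\beta_j^r$ has a model whose terms of positive through-degree satisfy
\[
|\omega|\le r\left(1-\tfrac1m\right)+c_j .
\]
The same bound then holds for $r$ belts stacked on any flat tangle of through-degree $j$, since the belts slide to its narrowest part. The claim is vacuous for $j=0$. For $j>0$, write $\beta_j^r=\beta_j^{r-1}\beta_j$ as an iterated cone of the products of $\beta_j^{r-1}$ with the terms of our model for $\beta_j$. Induction on $j$ handles the terms of smaller through-degree, whose shifts do not depend on $r$, and this determines $c_j\ge0$. Induction on $r$ handles the two copies of $1_j$.

Let $G$ be this model for $j=m$ and $r=2n$. A term of $G^0$ of positive through-degree has $|q|\le2n-2n/m+c_m$. A component of degree $(0,-2n)$ between $1_m$ and that term, in either direction, is therefore a morphism of unshifted flat tangles of quantum degree at most $c_m-2n/m$. There are finitely many flat tangles with these endpoints, and over $\Lambda$ their morphism spaces are finite dimensional. So the component vanishes when $n$ is large.
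\end{proof}

\begin{corollary}\label{C:belt}
Let $\delta$ be a $0$-framed unlink. Suppose that $L\cup\delta$ is the split union of a standard link and of pieces consisting of a component of $\delta$ and $0$-framed parallel meridians, half of them oriented each way. Let $\gamma$ be a cable of $\delta$, and form $\gamma_n$ by adding $n$ oppositely oriented pairs along each component. For large $n$, the map
\[
C(L\cup\gamma_n)\longrightarrow C(L\cup\gamma)
\]
given by incoming dotted annuli is zero on homology in degrees $h>0$.
\end{corollary}
\begin{proof}
By Proposition~\ref{P:ren} and tensor products, it suffices to show for one piece that the map factors, up to homotopy, through a complex supported in degrees $h\le0$. The piece is the closure of $m$ strands wearing belts, of which $b$ belong to $\gamma$. By Lemma~\ref{L:belt}, the map of a fixed number of annuli factors through the quotient complex $\Pi=(\cdots\to G^{-1}\to G^0_0)$. With $r$ times as many annuli, our map factors through the closure of $\beta_m^b\Pi^r$.

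A term of $\Pi^r$ in degree greater than $-r$ has a factor $G^0_0$. The $b$ belts slide off it, so it contributes only in its own degree, which is at most $0$. The other terms contribute in degrees at most $mb-r$. Take $r\ge mb$.
\end{proof}

\section{Covering links}
Let $U$ be the vertical axis together with $\infty$, so that $V=S^3-U=(\R^2-0)\times\R$. Let $\tV$ be its cyclic cover with deck group $\Z/p\Z\subset\F$. A \emph{lifted link} is a link $J\subset V$ of total winding number zero together with a lift $\tJ\subset\tV$ mapping homeomorphically to $J$. Lifted cobordisms in $V\times I$ are defined similarly.

Let $D$ be the diagram of a lifted link in $\R^2-0$. Choose a generic ray $\rho$ from the origin. It meets $D$ in points $u_1,\dots,u_m$, numbered from the outside. Let $\epsilon_i=1$ if $D$ runs counterclockwise at $u_i$, and $\epsilon_i=-1$ otherwise. Put
\begin{equation}\label{E:xi}
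\xi=\sum\epsilon_ix_{u_i}=X_{u_1}-X_{u_2}+\cdots-X_{u_m}.
\end{equation}
To see the equality, note that for $\epsilon_i=1,-1$ respectively, $\epsilon_ix_{u_i}$ is $X,\,X-H$ when $i$ is odd and $H-X,\,-X$ when $i$ is even. The multiples of $H$ cancel because half of the $\epsilon_i$ are positive. If the circles of a resolution are oriented as the boundary of the black region, then $\xi$ is the sum of their operators $X$ weighted by their winding numbers. Hence $\xi$ does not depend on $\rho$. Define
\[
Q(D)=C(D)/\xi C(D),
\]
and let $\pi\colon C(D)\to Q(D)$ be the projection.

Cut along $\rho$ and number the sheets of $\tV$. The lift gives a locally constant function $y$ on the strands of $D-\rho$, with values in $\Z/p\Z$, that jumps by $\epsilon_i$ at $u_i$. For a crossing $c$ let $w_c=y_{\rm over}-y_{\rm under}$. This is also independent of $\rho$. Let $a$ be a variable of degree $(2,2)$ and set
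\[
d_a=d+a\sum_cw_ch_c .
\]
Summing \eqref{E:slide} and collecting terms along the edges $e$ of $D$ gives
\begin{equation}\label{E:square}
d_a^2=a\sum_e\bigl(y(\text{start of }e)-y(\text{end of }e)\bigr)x_e=-a\xi .
\end{equation}
So $Q_a(D)=(Q(D)\otimes_\F\F[a],d_a)$ is a complex. Multiplication by $a$ is injective on it, with quotient $Q(D)$. Equation \eqref{E:slide} still holds with $d_a$ in place of $d$.

\begin{lemma}\label{L:maps}
A movie of a lifted dotted cobordism $\Gamma$ induces an $\F[H,a]$-linear chain map $Q_a(\Gamma)$. It has the same degree as $C(\Gamma)$, and modulo $a$ it is the map induced by $C(\Gamma)$ on $Q$. Its effect on homology is unchanged by moving a dot within a component of $\Gamma$.
\end{lemma}
\begin{proof}
Each move takes place in a small disk, and we choose $\rho$ to miss that disk. Any map supported in the disk then commutes with $\xi$. Births, deaths, saddles and dots commute with every $h_c$ and need no correction.

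Consider a Reidemeister move between tangles $D_0$ and $D_1$, with its usual map $f_0$. On each tangle write $d_a=d+ab$. The operator $db+bd$ is the same combination of dots at the endpoints for both tangles. Hence the graded commutators $\partial=[d,\cdot]$ and $\partial'=[b,\cdot]$ are anticommuting differentials on $\operatorname{Hom}(C(D_0),C(D_1))$. For $\partial$, this complex has no homology in negative degrees. Indeed, it is equivalent to the endomorphism complex of a flat tangle; for the third move one first composes with the inverse braid, as in \cite[\S8]{BN}.

We now solve $\partial f_k=-\partial'f_{k-1}$ for $k=1,2,\dots$ in turn. This is possible because the right side is a $\partial$-cycle of degree $1-2k$. The complexes are bounded, so $\sum a^kf_k$ is a finite sum. It commutes with $d_a$, and we extend it by the identity outside the disk.

All these maps commute with dots outside their disks. Together with \eqref{E:slide}, this gives the last statement.
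\end{proof}

We will never need $Q_a(\Gamma)$ to be independent of the movie or of the choices above.

Let $\ell(J)$ be the sum of the signs of the crossings with $w_c\ne0$. It is unchanged by Reidemeister moves in $\R^2-0$.

\begin{lemma}\label{L:split}
Suppose that $\tJ$ lies in a ball in $\tV$, and regard it as a link in $S^3$. Choose dots $x_1,\dots,x_{|J|}$, one on each component of $J$. Then there are a cycle $v\in Q_a(J)[a^{-1}]$ of degree $(0,\hat s(\tJ)+\ell(J)+1)$ and integers $e,e'\ge1$ such that $H^{e'}x_1\cdots x_{|J|}v$ is homologous to $H^e\alpha_J$.
\end{lemma}
\begin{proof}
Isotope $\tJ$ into a small ball. The projection of a generic such isotopy to $V$ is a sequence of Reidemeister moves and of changes at crossings with $w_c\ne0$. At its end we have a diagram with $\xi=0$ and all $w_c=0$, whose complex is $C(\tJ)\otimes\F[a]$.

The crossing changes induce isomorphisms once $a$ is inverted, as in \cite{BS}. Let $\sigma$ be the saddle from the oriented resolution to the other one, and let $\sigma'$ be its reverse. At a positive crossing the two components of $d_a$ are $(\sigma,\lambda\sigma')$, where $\lambda=\pm aw_c$. At the changed crossing they are $(\lambda\sigma,\sigma')$, because $w_c$ and the sign in the definition of $h_c$ both change. The isomorphism is $1$ on the oriented resolution and $\lambda$ on the other. It has degree $(0,-2)$ and fixes $\alpha$, and the change lowers $\ell$ by $2$.

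Composing these isomorphisms and their inverses with the maps of Lemma~\ref{L:maps}, we get a chain map
\[
C(\tJ)\otimes\F[a^{\pm1}]\longrightarrow Q_a(J)[a^{-1}]
\]
of degree $(0,\ell(J))$. Now invert $H$. The splitting in Section~\ref{S:BN} applies to $d_a$, and $\xi\alpha_o=0$ because each component has winding number zero. So at every step the homology is free on the $\alpha_o$. Each map commutes with a dot on every component and is therefore diagonal. For a Reidemeister move, the diagonal entry at $\alpha$ has homological degree zero. It therefore equals its value at $a=0$, which is a unit of $\F[H^{\pm1}]$.

Let $v$ be the image of a cycle realizing $\hat s(\tJ)$. The product of the dots kills every $\alpha_o$ except $\alpha_J$. After rescaling $v$ by an element of $\F$, the class of $x_1\cdots x_{|J|}v$ is thus a power of $H$ times $\alpha_J$ in the localized homology. Clearing denominators and torsion gives the statement.
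\end{proof}

Passing from $C$ to $Q$ loses information, but belts around the axis recover it. Give $U$ the zero framing.

\begin{lemma}\label{L:axis}
Work over $\Lambda$. For each $m$ there is an $n$ with the following property. Let $D$ meet $\rho$ in $m$ points, and let $A$ be the cobordism from $D$ to $D'$ that adds $n$ outgoing dotted annuli along $U$. Then there is a chain map $\kappa\colon Q(D)\to C(D')$, preserving $h$, such that $\kappa\pi\simeq C(A)$ and $\pi\kappa$ is homotopic to the map induced by $C(A)$ on $Q$.
\end{lemma}
\begin{proof}
A parallel copy of $U$ is a belt around the $m$ strands that cross $\rho$. So we may take the movie of $A$ to lie in a rectangle beside $\rho$. By Lemma~\ref{L:belt}, the map in that rectangle is homotopic to $gf$, where $f\colon1_m\to G$ takes values in $G^0_0$ and $g\colon G\to\beta_m^{2n}$ is an equivalence. A flat tangle of through-degree zero joins the points $u_i$ in pairs of opposite parity. By \eqref{E:xi}, $\xi$ vanishes on the image of $f$. Hence $f\xi=\xi f=0$, and $gf$ descends to the required map $\kappa$. The homotopy is supported in the rectangle, so it commutes with $\xi$ and descends to $Q$.
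\end{proof}

\section{The genus inequality}
Let $W$ be the complement of an open ball in $\#^b\CPb$, where $b\ge0$.

\begin{theorem}\label{T:main}
Suppose that the unknot $U\subset\partial W$ bounds a null-homologous disk $\Delta\subset W$. Let $\Sigma\subset W-\Delta$ be a connected surface with nonempty boundary $J$, whose homology class has all its coordinates in $\{0,\pm1\}$. Suppose that $\Sigma$ lifts to the $\Z/p\Z$ cover of $W-\Delta$, and that the boundary $\tJ$ of the lift lies in a ball in $\tV$. Then
\[
\hat s(\tJ)+\ell(J)\le1-\chi(\Sigma).
\]
\end{theorem}

\subsection{Two handle descriptions}
Let $M=B^4\cup-W\cong\#^b\CP$. Together with a standard disk in $B^4$, the disk $\Delta$ forms a null-homologous sphere. Write $\varphi$ for linking number with this sphere. A thin neighborhood of $\Delta$ is a $0$-framed $2$-handle attached to $B^4$ along $U$. Extend this to a handle decomposition of $M$ with one $0$-handle and one $4$-handle. Let $M_1$ be the union of the $0$- and $1$-handles, let $Y=\partial M_1$, and let $Z$ be the union of $Y\times I$ and the $2$-handles.

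Slide the feet of each $1$-handle through $V-J$ into a small ball that misses $J$ and projects away from $\rho$. Let $\mu_i$ be the loop that runs over the $i$-th handle and closes up in its ball. Taking a foot around a meridian of $U$ changes $\varphi(\mu_i)$ by one, so we may assume that $\varphi(\mu_i)=0$. Since $W$ is simply connected, the cores of the $1$-handles are isotopic, rel endpoints and ignoring $\Delta$, to trivial arcs. Parametrize the handles by means of this isotopy, and draw them as an unlink $\delta$ of dotted circles in the small balls.

Now $Y$ is $0$-surgery on $\delta$, and $Z$ is described by a framed link $R\subset S^3-\delta$ containing $U$. On the complement of $\delta\cup U$, the map $\varphi$ is linking number with $U$. In particular, every component of a cable of $R$ or $\delta$ has winding number zero in $V$.

If we forget $\Delta$, there is a much simpler description of $Z$. By our choice of parametrization, the complement of $M_1$ is built from $Y\times I$ using $2$-handles along the $0$-framed meridians $\mu_i$ and along $b$ split $(+1)$-framed unknots, followed by a $4$-handle. It is simply connected. The $3$- and $4$-handles of our first decomposition form a regular neighborhood of a connected graph in it, and this graph is isotopic to an unknotted graph in the $4$-handle just mentioned. Therefore $Z$ is also described, rel $Y$, by the framed link $R'$ consisting of the $\mu_i$, the $b$ unknots, and a split $0$-framed unlink.

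By general position we may isotope $\Sigma$ into $Z$, fixing $J$ and avoiding $\Delta$. Its class in $H_2(Z,Y)$ has coefficient $0$ on each handle $\mu_i$, since $J$ is null-homologous in $Y$. By hypothesis it has coefficient $0$ or $\pm1$ on each $(+1)$-framed handle. Thus:
\begin{itemize}
\item[$(*)$] If $L'$ is a cable of $R'$ whose core disks represent $[\Sigma]$, then $L'\cup\delta$ has the form in Corollary~\ref{C:belt}, and $L'$ is a standard link in $S^3$.
\end{itemize}

\subsection{Negligible surfaces}
In this subsection coefficients are in $\Lambda$. Let $T\subset Z$ be a surface with boundary in $S^3-\nu\delta\subset Y$. Let $\delta^*\subset Y$ be the cores of the surgery solid tori. Make $T$ transverse to $\delta^*\times I$ and to the cocores of the handles $R$, and delete tubular neighborhoods of these. What remains lies in $(S^3-\nu\delta)\times I$. Its new boundary consists of a cable of $R$ at the top and of longitudes of $\delta$ on the side. Folding the side down into the bottom gives a cobordism
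\[
\Gamma_T\colon\ \partial T\cup(\text{a cable of }\delta)\longrightarrow(\text{a cable of }R)
\]
in $S^3\times I$. It misses $\nu'\delta\times I$ for a smaller neighborhood $\nu'\delta$. The description $R'$ gives a cobordism $\Gamma'_T$ in the same way.

Let $\Gamma$ be such a cobordism and $\gamma\subset\nu'\delta$ a cable of $\delta$. Form $\Gamma[r,\gamma,n]$ by adding to $\Gamma$ the product $\gamma\times I$, together with $r$ outgoing dotted annuli along each component of $R$ and $n$ incoming dotted annuli along each component of $\delta$. Other placements of the annuli change the induced map only by the isomorphisms that come from isotopies of the cables. A \emph{decoration} of $\Gamma$ is a polynomial over $\Lambda$ in dots on $\Gamma$.

\begin{definition}
A decorated cobordism $\Gamma$ is \emph{null} if there is an $r$ such that, for every $\gamma$, there is an $n$ for which $\Gamma[r,\gamma,n]$ induces zero on homology in all degrees $h>0$. The surface $T$ is \emph{negligible} if every decoration of $\Gamma_T$ is null.
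\end{definition}

The vanishing persists when $r$ or $n$ is increased. It is important that $r$ does not depend on $\gamma$.

\begin{lemma}\label{L:isotopy}
Whether $T$ is negligible depends only on its isotopy class in $Z$ rel boundary.
\end{lemma}
\begin{proof}
As in \cite{MN}, during a generic isotopy the intersections of $T$ with the cocores and with $\delta^*\times I$ move around, and pairs of them are created or cancelled. Between these events $\Gamma_T$ changes by isotopy and by composition with isotopies of the cables. Neither affects the definition.

The creation of a pair is a finger move. It adds an outgoing annulus along $R$, or an incoming one along $\delta$, and tubes it to $\Gamma=\Gamma_T$ at a point $u$. Let $\Gamma^+$ be the result. Let $\Gamma^\bullet$ and $\Gamma^\circ$ be the disjoint unions of $\Gamma$ with the dotted and the undotted annulus. The tube formula gives
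\begin{equation}\label{E:finger}
\pm C(\Gamma^+)\simeq C(\Gamma^\bullet)+(x_u-H)\,C(\Gamma^\circ),
\end{equation}
and this remains true with decorations and with $[r,\gamma,n]$ added. If a decorated $\Gamma$ is null, then so are $\Gamma^\bullet$ and $\Gamma^\circ$, whose maps factor through that of $\Gamma$. If $\Gamma^\bullet$ is null then so is $\Gamma$, by increasing $r$ or $n$. Every decoration of $\Gamma^+$ can be moved onto $\Gamma$. So if all decorations of $\Gamma$ are null, the same holds for $\Gamma^+$.

Conversely, suppose that all decorations of $\Gamma^+$ are null, and let $f$ be a decoration of $\Gamma$. If $(x_u-H)f\Gamma$ is null, then \eqref{E:finger} shows that $f\Gamma^\bullet$, and hence $f\Gamma$, is null. Over $\Lambda$ we have $(x_u-H)^{N+1}=(-H)^N(x_u-H)=0$. Descending induction on the power of $x_u-H$ now shows that $f\Gamma$ is null.
\end{proof}

\begin{proposition}\label{P:negligible}
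If $[T]=[\Sigma]$ in $H_2(Z,Y)$, then $T$ is negligible.
\end{proposition}
\begin{proof}
Using the description $R'$, isotope $T$ so that it consists of a part in a thin collar of $Y$, which gives $\Gamma'_T$, followed by the union $T_1$ of the core disks on a cable $L'$ of $R'$. The complement of the collar is again $Z$, so the description $R$ gives a cobordism $\Gamma_{T_1}$. Let $\gamma_1$ be its incoming cable of $\delta$. For this position of $T$,
\[
\Gamma_T[0,\gamma,n]=\Gamma_{T_1}[0,\gamma,0]\circ\Gamma'_T[0,\gamma\cup\gamma_1,n].
\]
In the factor on the right, the annuli may be postponed until after $\Gamma'_T$. With any decoration, the induced map therefore factors through the map of Corollary~\ref{C:belt} for $L'$ and $\gamma\cup\gamma_1$. That corollary applies by $(*)$. So $T$ is negligible in this position, and by Lemma~\ref{L:isotopy} in every position.
\end{proof}

The isotopy in this proof may pass through $\Delta$, and it need not lift to the cover. However, we will apply the proposition to the core disks on a cable of $R$. Then $\Gamma_T$ is a product, and the cobordism that kills the classes of positive degree only adds annuli. That cobordism does lift.

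\subsection{Proof of Theorem~\ref{T:main}}
Take $v,e,e'$ from Lemma~\ref{L:split}, and put $z=H^e\alpha_J$ and $N=e'+|J|-1$. The quantum degree of $z$ satisfies
\begin{equation}\label{E:degree}
q(z)+2N=\hat s(\tJ)+\ell(J)-1 .
\end{equation}
We will show that a suitable cobordism makes $z$ divisible by $H^N$.

A \emph{stage} is a cobordism $\Gamma$ obtained from $\Gamma_\Sigma$ by adding finitely many outgoing dotted annuli along $R$. Write $L$ for its outgoing cable. The core disks on $L$ represent $[\Sigma]$. For a cable $\gamma\subset\nu'\delta$, let
\[
\Gamma_\gamma\colon J\longrightarrow L\cup\gamma
\]
be the cobordism that first creates $\gamma$ and the incoming cable of $\Gamma$ by parallel disks, and then follows $\Gamma\cup(\gamma\times I)$. It lies in $V\times I$. It lifts, because $\Sigma$ lifts and $\varphi$ is linking number with $U$. We use one fixed lift of $\nu'\delta$ for all $\gamma$.

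Work over $\Lambda=\F[H]/(H^N)$. Say that a stage has \emph{order $k$} if for every $\gamma$ there is a cycle $z_\gamma\in Q_a(L\cup\gamma)$ of homological degree zero such that
\begin{enumerate}
\item $a^kz_\gamma$ is a boundary, and
\item modulo $a$, the cycle $z_\gamma$ is homologous to $\pm\pi C(\Gamma_\gamma)z$.
\end{enumerate}

\smallskip\noindent\emph{Step 1: the stage $\Gamma_\Sigma$ has some order.} By Lemma~\ref{L:split} there is a $k$ such that $a^kv$ lies in $Q_a(J)$ and $a^kz$ is homologous there to $H^{e'}x_1\cdots x_{|J|}a^kv$. Put $z_\gamma=Q_a(\Gamma_\gamma)z$. Since $\Sigma$ is connected, Lemma~\ref{L:maps} lets us move all the dots to one point. So $a^kz_\gamma$ is homologous to $H^NQ_a(\Gamma_\gamma)(x_1a^kv)$, which is zero over $\Lambda$.

\smallskip\noindent\emph{Step 2: if a stage has order $k\ge1$, then some stage has order $k-1$.} The number of points in which $L\cup\gamma$ meets $\rho$ does not depend on $\gamma$. So a single number of annuli along $U$ serves in Lemma~\ref{L:axis} for all $\gamma$. Let $A$ add these annuli, changing $L$ to $L_1$. Apply Proposition~\ref{P:negligible} to the core disks on $L_1$. It gives an $r$ such that, for each $\gamma$, some cobordism
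\[
\Omega=(L_1\times I)[r,\gamma,n]\colon\ L_1\cup\gamma_n\longrightarrow L_2\cup\gamma
\]
is zero on the homology of $C$ in positive degrees. Let $\Gamma^*$ be the stage with outgoing cable $L_2$. It does not depend on $\gamma$.

Fix $\gamma$ and choose $n$ as above. Write $a^kz_{\gamma_n}=d_a\theta$, where $\theta$ has homological degree $2k-1>0$. The reduction $\theta_0$ of $\theta$ modulo $a$ is a cycle in $Q(L\cup\gamma_n)$. The cobordism $\Omega A$ lifts; put $\Phi=Q_a(\Omega A)$. By Lemma~\ref{L:axis}, the reduction of $\Phi\theta$ is homologous to $\pi C(\Omega)\kappa\theta_0$. This is a boundary, because $\kappa\theta_0$ is a cycle of positive degree in $C(L_1\cup\gamma_n)$. Hence
\[
\Phi\theta=d_a\eta+a\theta'
\]
for some $\eta$ and $\theta'$. Applying $d_a$ and cancelling $a$ gives $a^{k-1}\Phi z_{\gamma_n}=d_a\theta'$.

The composite $\Omega A\Gamma_{\gamma_n}$ is isotopic to $\Gamma^*_\gamma$ together with trivial dotted spheres, formed by the incoming annuli and the disks on their boundaries. So $\Phi z_{\gamma_n}$ satisfies (2) for $\Gamma^*$, and $\Gamma^*$ has order $k-1$.

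\smallskip\noindent\emph{Step 3: comparing degrees.} We now have a stage of order zero, so $\pi C(\Gamma_\gamma)z$ is a boundary for every $\gamma$. Applying $\kappa$ once more gives a stage $\Gamma$ for which $C(\Gamma_\gamma)z$ is itself a boundary over $\Lambda$, for every $\gamma$. Returning to $\F[H]$ coefficients, the homology class of $C(\Gamma_\gamma)z$ is divisible by $H^N$.

Let $T$ be the union of the core disks on the outgoing cable $L$. The second description of $Z$ gives a cobordism $\Gamma'_T\colon L\cup\gamma\to L'$ for some $\gamma$. By $(*)$, the link $L'$ is standard. Put
\[
\Theta=\Gamma'_T\circ\Gamma_\gamma\colon J\longrightarrow L'.
\]
As an abstract surface, $\Theta$ is obtained by deleting $|L'|$ disks from the disjoint union of $\Sigma$ and some spheres with one dot each. So $C(\Theta)$ has quantum degree $\chi(\Sigma)-|L'|$. Every component of $\Theta$ meets $J$ or carries a dot. Thus only the given orientation of $\Theta$ contributes to $C(\Theta)z$ after inverting $H$, and the result is a nonzero multiple of $\alpha_{L'}$.

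Dividing the class of $C(\Theta)z$ by $H^N$ and using Proposition~\ref{P:ren}, we find
\[
q(z)+2N+\chi(\Sigma)-|L'|\le s(L')-1=-|L'| .
\]
By \eqref{E:degree}, this is the inequality of the theorem. \qed

\section{Bing doubles}
We first deduce the statements about covers.

\begin{proof}[Proof of Theorem~\ref{T:cover}]
The intersection form of $\tE$ vanishes, for the following standard reason. The exterior of $S$ is a homology circle, so $t-1$ acts invertibly on the positive degree homology of its infinite cyclic cover, with any field coefficients. If $p=0$, then $H_2(\tE;\Q)$ is a torsion $\Q[t^{\pm1}]$-module, and the equivariant intersection form is zero. If $p>0$, then $t^p-1=(t-1)^p$ over $\F_p$, and $H_2(\tE;\F_p)=0$.

We may assume that the surface is connected, that the ball projects homeomorphically to $S^4-S$, and that the surface misses the other translates of the ball. The surface then projects to a generically immersed one with, say, $j$ double points. Take the image of the ball, a small ball at each double point, and a small ball centered on $S$. Join these into a single ball along arcs that miss both surfaces, and let $W$ be its complement.

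Theorem~\ref{T:main} applies with $b=0$ and $\chi(\Sigma)=1-2g-2j$. The link $J$ is the split union of $K$ and $j$ Hopf links, each lying in its own ball in $V$. The two components of each Hopf link lift to different sheets. So $\tJ$ is the split union of $K$ and $2j$ unknots, and $\hat s(\tJ)\ge s(K)+2j$ by \eqref{E:shat}.

Up to sign, $\ell(J)$ is twice the signed number of double points. Close up the original surface in $\tE$ by a Seifert surface for $K$. Then twice that number is the sum of the intersection numbers of the closed surface with its other translates, which is zero. Theorem~\ref{T:main} gives $s(K)+2j\le2g+2j$. Reversing the orientation of $S^4$ gives the same bound for $-s(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:lift}]
We prove it in any characteristic, for links whose lifts lie in balls in $\tV$. This condition is automatic when $p=0$. Suppose that $J_0\cup U$ and $J_1\cup U$ are concordant. Cap off $S^3\times I$ with two balls, and cap off the concordance of $U$ with standard disks. This gives a $2$-knot $S$. The annulus from $J_0$ to $J_1$ lifts to $\tE$, and its two ends lie in the boundaries of $4$-balls over the caps. Join these balls along an arc in the lifted annulus. Then $\tJ_0\#-\tJ_1$, or its mirror image, bounds a disk in the complement of the resulting ball. By Theorem~\ref{T:cover}, $s(\tJ_0)=s(\tJ_1)$.
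\end{proof}

Let $B(K,t)=J\cup U$ be the Bing double formed with the framing $t$. For $t=0$, the first part of the next lemma is the observation of \cite{CLR}.

\begin{lemma}\label{L:bing}
The lift $\tJ$ lies in a ball in $\tV$ and has the knot type $K\#K^r$. Moreover, $\ell(J)=-2t$.
\end{lemma}
\begin{proof}
Start with the Borromean rings $J\cup U\cup\eta$, where $\eta$ is the meridian of the solid torus containing the Bing pattern. By their symmetry, $J$ may be drawn in $V$ as the boundary of a long thin horizontal disk that runs almost once around the axis, with its two ends hooked through the small circle $\eta$. We obtain $B(K,t)$ by tying the two strands through $\eta$ into $t$-framed parallel copies of $K$.

These strands are oppositely oriented, and their sheets differ by one. So $\tJ$ uses one strand in each of two different lifts of the box containing $K$. It is the boundary of a disk, with $K$ tied into one end and $K^r$ into the other. The crossings with $w_c\ne0$ are those between the two strands, and their signs add up to $-2t$.
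\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bing}]
If $B(K)$ and $B(K')$ are concordant, then Lemma~\ref{L:bing} and the proof of Corollary~\ref{C:lift} give $s(K\#K^r)=s(K'\#K'^r)$. The invariant $s$ is additive and does not depend on the orientation of a knot, so $s(K)=s(K')$. If $B(K)$ is concordant to a split link, the components of that link are slice, since those of $B(K)$ are unknotted. Then $B(K)$ is concordant to the unlink, which is the Bing double of the unknot.
\end{proof}

\section{Whitehead doubles}
A slice disk for a Whitehead double does not come with a second surface to lift. Blowing up the clasp supplies one. This is the reason for allowing $b>0$ in Theorem~\ref{T:main}.

\begin{proof}[Proof of Theorem~\ref{T:whitehead}]
Put $D=D_+(K,t)$. Suppose that $D$ bounds a null-homologous disk in a punctured $\#^b\CPb$. Then the trace $X_0(D)$ of $0$-surgery on $D$ embeds in $\#^b\CP$, and the embedding is zero on $H_2$.

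Frame the components $J$ and $U$ of $B(K,t)$ by $+1$ and $0$. Blowing down $J$ puts a left-handed full twist in two oppositely oriented strands of $U$, which creates a positive clasp. So the trace of this framed link is $X_0(D)\#\CP$, and it embeds in $\#^{b+1}\CP$. Let $W$ be the complement of its $0$-handle, with the orientation reversed. The cores of the $2$-handles are disjoint disks $\Sigma$ and $\Delta$ in $W$, bounded by $J$ and $U$. The disk $\Delta$ is null-homologous, and $\Sigma$ represents a generator of the new summand. Being a disk, $\Sigma$ lifts. Theorem~\ref{T:main} and Lemma~\ref{L:bing} give
\[
2s(K)-2t\le0,
\]
contrary to the hypothesis $t<s(K)$.

Finally, suppose that $nD$ is slice for some $n\ge1$. Then $D$ is concordant to the sum of $n-1$ copies of $-D$. The knot $-D$ is unknotted by changing one negative crossing, so it bounds a null-homologous disk in a punctured $\CPb$. Hence $D$ bounds such a disk in a punctured $\#^{n-1}\CPb$, which we have just ruled out.
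\end{proof}

\end{document}
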